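\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\St}{\mathbb S}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\g}{\mathfrak g}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sW}{\mathsf W}
\newcommand{\sk}{\mathsf k}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
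\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hf}{Hf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Boundary universality for the planar $\vp^4$ model:\\
Pfaffian relations and the Ising scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the critical nearest-neighbour $\vp^4$ model on the half-plane, at an arbitrary value of the quartic coupling. We prove that all of its boundary spin correlations converge, after rescaling, to those of the critical Ising model, namely to $\Pf[1/(x_j-x_i)]$. In particular, the boundary two-point function decays with the Ising exponent $\eta_\parallel=1$. The proof is not perturbative and uses no exact solution.

We first show that the Pfaffian relations hold asymptotically, as conjectured by Gunaratnam, Panagiotis, Panis and Severo. We then identify the two-point function. The Pfaffian relations attach a canonical system to the scaling limit of every strip, and reflection positivity forces its coefficients to be constant.
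\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{The $\vp^4$ model.}
Fix $g>0$ and $\alpha\in\R$, and let $P(\vp)=g\vp^4+\alpha\vp^2$. On a finite set $D\subset\Z^2$ with a field $h\in\R^D$, the $\vp^4$ model is the probability measure
\[
\av{F}_{D,h}=\frac1{Z_D(h)}\int_{\R^D}F(\vp)\exp\Big(\beta\sum_{x\sim y}\vp_x\vp_y+\sum_x h_x\vp_x-\sum_xP(\vp_x)\Big)\dd\vp .
\]
The Ising model is the limit $g\to\infty$ with $\alpha=-2g$. There is a critical point $\beta_c\in(0,\infty)$, with exponential decay below it and spontaneous magnetisation above it \cite{ABF}.

\paragraph{Universality.}
The main prediction about this model is that at $\beta_c$, for every $g$ and $\alpha$, it has the same critical exponents and scaling limit as the Ising model. In the plane the Ising side of the comparison is explicit. On the free boundary of a half-plane, for example, the critical two-point function decays like the inverse of the distance \cite{MW}, and the higher correlations are its Pfaffians \cite{GBK}. These facts rest on free fermions, which the lattice $\vp^4$ model does not have.

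\paragraph{Rigorous results.}
Universality of correlation functions is known for small perturbations of the planar Ising model. This covers energy correlations \cite{GGM}, boundary spin correlations \cite{CGG} and, recently, bulk spin correlations \cite{OAI}. Without a small parameter, much is known about the qualitative behaviour of $\vp^4$ and related models \cite{ABF,GPPS,GPPS2,PV,GKPPS,EHL}. As far as we know, however, no critical exponent or scaling limit of spin correlations has been identified for the planar $\vp^4$ model at a general coupling.

\paragraph{Pfaffian relations.}
Van Engelenburg, Heeney and Lis \cite{EHL} used double cluster swapping to show that exact Pfaffian relations essentially characterise planar Ising models. For $\vp^4$ they can therefore only emerge at large distances. Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} proved that they do emerge for critical finite-range Ising models. The same was conjectured for $\vp^4$ in \cite[Problem 2]{GPPS}; see also \cite[Section 2]{EHL}. Such relations reduce all boundary correlations to the two-point function, but they leave that function undetermined.

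\paragraph{Two results.}
We prove the conjecture for the nearest-neighbour model, and we determine the two-point function. Together these results give the full boundary scaling limit.

\section{Main results}

\subsection{Setup and results}
Measures on infinite sets are limits along increasing finite sets, and a zero field is omitted from the notation. Unless stated otherwise, $\beta=\beta_c$. Let $\HH=\Z\times\{0,1,\dots\}$, write $\vp_t=\vp_{(\lfloor t\rfloor,0)}$, and set
\[
G(t)=\av{\vp_0\vp_t}_\HH .
\]
Pfaffians and hafnians are specified by their entries above the diagonal.

\begin{theorem}\label{thm:pf}
Let $g>0$, $\alpha\in\R$ and $n\ge1$. For integers $t_1<\dots<t_{2n}$,
\[
\av{\vp_{t_1}\cdots\vp_{t_{2n}}}_\HH=(1+o(1))\Pf[G(t_j-t_i)]
\qquad\text{as }\min_i(t_{i+1}-t_i)\to\infty .
\]
\end{theorem}

\begin{theorem}\label{thm:limit}
Let $g>0$, $\alpha\in\R$ and $n\ge1$. For real numbers $x_1<\dots<x_{2n}$,
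\[
\lim_{L\to\infty}G(L)^{-n}\av{\vp_{Lx_1}\cdots\vp_{Lx_{2n}}}_\HH=\Pf\Big[\frac1{x_j-x_i}\Big].
\]
In particular $G(L)=L^{-1+o(1)}$. Moreover, $G(L)\le C/L$.
\end{theorem}

\begin{remark}
The limit is taken along the full sequence. It does not depend on $g$ or $\alpha$, and it is M\"obius covariant with weight $1/2$. We do not prove that $LG(L)$ has a positive limit, and we do not identify the bulk correlations.
\end{remark}

\subsection{Proof strategy}
Part \ref{part:1} begins with estimates that take the place of Russo--Seymour--Welsh theory. The FKG inequality of \cite{EHL} shows that the effective coupling between two boundary conditions is subadditive. This reduces mixing to an estimate for one flat segment, which we prove with a switching lemma. Theorem \ref{thm:pf} then follows by the mechanism of \cite{ADTW}: two crossing walks are joined by the loops of an independent copy.

In Part \ref{part:2} we take a scaling limit of all strips at once. The Pfaffian relations make the boundary two-point function totally positive, as Lis \cite{Lis} found for the Ising model. It follows that the strip of width $b$ is described by a canonical system, that is, by a Dirac equation on an interval with unknown coefficients. This system is symmetric about its midpoint. Using reflection positivity parallel to the boundary, we show that it agrees with the systems of all wider strips \emph{up to a point strictly beyond that midpoint}. The common system is then locally symmetric about a dense set of points, which forces its coefficients to be constant.

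\subsection{Standard tools}
Positive constants $c,C$ may depend on $g$ and $\alpha$, and $\asymp$ means equality up to such constants. We use the supremum norm and write $\Lambda_n=[-n,n]^2$ and $\vp_A=\prod_{x\in A}\vp_x$. A \emph{ghost} is an extra $\pm1$ spin with non-negative couplings to the sites. A non-negative field is equivalent to a ghost.

The following facts can be found in \cite{GJ,Sim,SG}.
\begin{itemize}
\item \emph{Griffiths and Ginibre.} Correlations increase with the couplings and with non-negative fields. They decrease when a mass $\mu_x\vp_x^2$, $\mu_x\geq 0$, is added to $P$. Also $\av{\vp_A}_h\le\av{\vp_A}_{|h|}$.
\item \emph{FKG and GHS.} The covariance $\av{\vp_x;\vp_y}_h$ is non-negative for every $h$, and decreases in $h\ge0$.
\item \emph{Gaussian inequality.} In zero field, $\av{\vp_A}$ is at most the hafnian of the two-point functions.
\item The Lee--Yang theorem holds. So do reflection positivity and the Messager--Miracle-Sol\'e (MMS) inequalities, for coordinate and diagonal mirrors.
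\item At $\beta_c$ the Simon--Lieb and MMS inequalities give
\begin{equation}\label{eq:simon}
\av{\vp_0\vp_n}_{\Z^2}\ge c/n .
\end{equation}
\end{itemize}
For two independent copies put $\vp^\pm=(\vp\pm\vp')/2$. In zero field \cite[Proposition 5]{EHL} gives
\begin{equation}\label{eq:pos}
\EE[\vp^+_A\vp^-_B]\ge0 .
\end{equation}
In particular, for any labelling of four spins, their Ursell function satisfies
\begin{equation}\label{eq:u4}
U_4(\sigma_1,\sigma_2,\sigma_3,\sigma_4)\ge-2\av{\sigma_1\sigma_3}\av{\sigma_2\sigma_4}.
\end{equation}

Let $\Psi_D$ be the FK representation of $\sgn\vp$ given $|\vp|$. It increases with $D$ and is positively associated jointly with $|\vp|$ \cite{GPPS2}. By uniqueness of the infinite cluster \cite{BK}, $\Psi_{\Z^2}$ does not percolate if $\av{\vp_0\vp_n}_{\Z^2}\to0$.

\section{The representation}\label{sec:rep}
We use a version of the tangled currents of \cite{GPPS}. We construct it directly, in a form that also exhibits the walks of Brydges, Fr\"ohlich and Spencer \cite{BFS}. Graphs in this section are finite, and ghost couplings are bounded by a fixed constant.

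\subsection{Diagrams}
Let $\Gamma'\subset\Gamma$ be graphs with the same vertices, and let $A,B$ be disjoint sets of \emph{sources}. To expand $\av{\vp_A}_\Gamma\av{\vp'_B}_{\Gamma'}$, write
\begin{equation}\label{eq:U}
P(\vp)+P(\vp')=U(\vp^2+\vp'^2)-\tfrac g2(\vp^4+6\vp^2\vp'^2+\vp'^4),\qquad U(s)=\tfrac32gs^2+\alpha s .
\end{equation}
The quartic bracket is the sum over all colourings of four legs by $\vp$ and $\vp'$ that use each colour an even number of times. Expand the exponentials of this term and of the edge terms in power series. By rotation invariance, $\int\vp^{2j}\vp'^{2k}e^{-U}$ is a function of $j+k$ multiplied by $(2j-1)!!(2k-1)!!$, which is the number of matchings that respect colours.

The result is a sum of non-negative weights over coloured diagrams. A \emph{diagram} consists of:
\begin{itemize}
\item some copies of every edge;
\item some four-legged vertices at every site, called \emph{links};
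\item one leg for every source that is a site;
\item at every site, a perfect matching of all half-edges and legs there.
\end{itemize}
We view it as a graph whose vertices are the links, sources and ghosts, together with some closed cycles. Its weight does not depend on the colours. The part coloured $\vp'$ can be any subgraph that uses only edges of $\Gamma'$ and has odd degree exactly at $B$. Let $\mathcal F_B$ be the event that such a subgraph exists. On this event, the number of such subgraphs is the same as for $B=\emptyset$. Writing $\PP^{A,B}$ for the normalised measure, we obtain the \emph{switching lemma}
\begin{equation}\label{eq:switch}
\av{\vp_A}_\Gamma\av{\vp_B}_{\Gamma'}\PP^{A,B}(\mathcal E)=\av{\vp_{A\cup B}}_\Gamma\,\PP^{A\cup B,\emptyset}(\mathcal E\cap\mathcal F_B)
\end{equation}
for every event $\mathcal E$ of the uncoloured diagram.

\subsection{Walks and times}
For a single copy, expand only the edge terms and use
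\begin{equation}\label{eq:times}
\int_\R\vp^{2j}F(\vp^2)\dd\vp=(2j-1)!!\int_\R\int_{\R_+^j}F\Big(s^2+2\sum_it_i\Big)\dd t\dd s .
\end{equation}
This gives a matching at every site. We call its pairs \emph{passages}, and each passage carries a \emph{time} $t_i$. The passages assemble into loops, and into walks that end at sources or ghosts. Set $r_x^2=s_x^2+2\sum_it_{x,i}$, with $r=1$ at ghosts. Given $r$, the edge multiplicities form an Ising random current with couplings $\beta_{xy}r_xr_y$, where $\beta_{xy}$ is the coupling of the edge. Without sources, $r$ has the law of $|\vp|$.

\begin{lemma}\label{lem:poisson}
The measure $\PP^{A,B}$ can be coupled with two independent configurations of this kind so that every walk and loop is connected in the diagram. Given the two configurations, the numbers of links between pairs of passages at the same site are independent Poisson variables. For passages with times $t$ and $t'$, the mean is $12gtt'$ if they belong to different copies and $4gtt'$ otherwise.
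\end{lemma}
\begin{proof}
Regard a link as two marks with two legs each. The legs are paired by colour if both colours occur, and in a fixed way otherwise. Erasing the marks leaves a matching in each copy. The number of matchings that place $q_i$ given marks on passage $i$, and close the remaining $q_0$ marks into cycles, is $(2q_0-1)!!\prod_i2^{q_i}q_i!$. By \eqref{eq:times}, this has the same effect as inserting $s^{2q_0}\prod_i(2t_i)^{q_i}$. Summing over all links restores the factor $\exp\frac g2(r^4+6r^2r'^2+r'^4)$, so the two configurations are independent by \eqref{eq:U}. The terms of this sum give the stated Poisson law.
\end{proof}

We have $P(\sqrt{r^2+2t})=P(r)+P(\sqrt{2t})+4gtr^2$. Hence, once some walks with total times $(t_x)$ are fixed, the rest of the configuration is that of a model with extra masses $4gt_x$. This has two consequences.
\begin{enumerate}[(W1)]
\item The contribution of a given walk to $\av{\vp_x\vp_y}_D$ is an integral of $\av{e^{-4g\sum_z t_z\vp_z^2}}_D$, so it decreases with $D$.
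\item Given any other walks, the total weight of the walks from $x$ to $y$ that visit $z$ is at most $C\av{\vp_x\vp_z}\av{\vp_z\vp_y}$.
\end{enumerate}
For (W2), cut the walk at the step by which it first enters $z$, and use that
\begin{equation}\label{eq:step}
\beta\av{\vp_x\vp_u}\le\av{\vp_xP'(\vp_v)}\le C\av{\vp_x\vp_v}\qquad\text{for }u\sim v .
\end{equation}
This follows from integration by parts, the Gaussian inequality and the next lemma.

\begin{lemma}\label{lem:moment}
We have $\EE r_x^4\le C$, uniformly in the graph and in the set of sources. This remains true with extra non-negative masses, and with extra factors $e^{-\mu_xt}$, $\mu_x\geq 0$, on the passages at each site $x$.
\end{lemma}
\begin{proof}
Let $d_x$ be the number of half-edges and legs at $x$. Fix everything except $r_x$, keeping the ratios $t_{x,i}/r_x^2$. Then $r_x$ has density proportional to $r^{d_x}e^{-P(r)}$ times a decreasing function, so $\EE[r_xP'(r_x)]\le1+\EE d_x$.

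Given $r$ and the other multiplicities, the multiplicity of $xy$ is Poisson with parameter $\beta_{xy}r_xr_y$, conditioned on its parity and reweighted by a decreasing function. Here we use that, before reweighting, $1-s_x^2/r_x^2$ has law $\mathrm{Beta}(d_x/2,1/2)$, which increases with $d_x$. The mean multiplicity is thus at most $1+\beta_{xy}r_xr_y$. Conclude by choosing $x$ to maximise $\EE r_x^4$.
\end{proof}

\subsection{Links}
Let $\cW$ be the family of walks of the first copy that end at a given source or ghost. Let $\gamma'$ be either empty or another walk of that copy, issued from a given source. Let $\cW'$ be one of the following families in the second copy:
\begin{enumerate}[(a)]
\item the walks that end at a given source or ghost;
\item the loops that visit a site of $\gamma'$;
\item the loops that are linked to $\gamma'$.
\end{enumerate}

\begin{lemma}\label{lem:link}
Condition on $\gamma'$ with its times, and on $\cW$ and $\cW'$ without their times. Among the sites visited by both $\cW$ and $\cW'$, those at which $\cW$ is linked to $\cW'\cup\gamma'$ dominate a Bernoulli set of density $c$.
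\end{lemma}
\begin{proof}
Let $t_x$, $t'_x$ and $t''_x$ be the total times of $\cW$, $\cW'$ and $\gamma'$ at such a site. The times of $\cW$ and $\cW'$ are conditionally independent. Condition further on their times at all other sites, and on the proportions between their passage times at $x$.

In each copy, what remains is a configuration covered by Lemma \ref{lem:moment}. In case (b) some edges are deleted. In case (c) the remaining passages at each site $y$ carry the factors $e^{-12gt''_yt}$. Also in case (c), each loop of $\cW'$ carries the probability of being linked to $\gamma'$, which increases with its times. The logarithmic derivatives of the densities of $t_x$ and $t'_x$ are therefore at least $-C(1+t_x+t''_x)$ and $-C(1+t'_x)$ respectively.

So with probability at least $c$ we have $t_x\ge1/(1+t''_x)$ and $t'_x\ge1$. On this event the mean number of the required links is at least $4gt_x(t'_x+t''_x)\ge4g$.
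\end{proof}

\part{Pfaffian relations}\label{part:1}

\section{Correlation inequalities}

\subsection{The effective coupling}
For non-negative fields $h,h'$ on $D$, define
\[
J_D(h,h')=\tfrac12\log\frac{Z_D(h+h')}{Z_D(h-h')}.
\]
Its hyperbolic tangent is the correlation of two ghosts attached by $h$ and $h'$. So it increases with $D$, $h$ and $h'$.

\begin{lemma}\label{lem:subadd}
$J_D(h_1+h_2,h')\le J_D(h_1,h')+J_D(h_2,h')$.
\end{lemma}
\begin{proof}
Take independent copies $\vp$ and $\vp'$ with fields $h+h'$ and $h-h'$. Then
\[
\partial_{h_u}\partial_{h_v}J_D=2\,\mathrm{Cov}(\vp^+_u,\vp^-_v).
\]
The rotated spins $\vp^+$ and $\vp^-$ see the non-negative fields $2h$ and $2h'$. In double cluster swapping, $\vp_u^\pm$ may be replaced by $|\vp^\pm_u|$ times the indicator that $u$ is joined to the ghost in $\omega^\pm$. The quadruple $(|\vp^+|,-|\vp^-|,\omega^+,-\omega^-)$ satisfies the FKG inequality \cite[Proposition 6]{EHL}. That statement has a field on $\vp^+$ only, but the proof is unchanged: a field on $\vp^-$ gives its factor in the density the same form as the factor of $\vp^+$. So the covariance is non-positive, an inequality of the type found by Lebowitz \cite{Leb}. Since $J_D(0,h')=0$, the lemma follows.
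\end{proof}

The spins are unbounded, so we need a way to replace large boundary fields by bounded ones.

\begin{lemma}\label{lem:cut}
There is a constant $h_*$ such that the following holds for large $L$. Let $\sigma$ be a spin or a ghost. Suppose that the field and the ghost couplings lie in $[0,L^{10}]$ and vanish within distance $L/3$ of a set $E$ of edges. Then $\av\sigma$ does not decrease if we delete $E$ and put the field $h_*$ on its endpoints.
\end{lemma}
\begin{proof}
Choose $m_*\ge2$ such that $4gm^3+2\alpha m\ge(4\beta+1)m^2$ for all $m\ge m_*$. For $s\in[0,1]$, give each edge of $E$ the coupling $s\beta$, and add the field $(1-s)\beta m_*$ at both of its ends.

Let $m_x=\av{\vp_x}$. Integration by parts and $\av{\vp_x^3}\ge m_x^3$ show that
\[
m_x>m_*\quad\Longrightarrow\quad m_x^2\le\max\big(h_x,\max_{y\sim x}m_y\big),
\]
where $h_x$ is the original field plus the ghost coupling. First, this gives $\max_x m_x\le2L^5$. Second, it gives $m_x\le m_*$ at the endpoints of $E$. Otherwise $m$ would grow doubly exponentially along a path of about $L/3$ steps.

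By GHS, $\av{\sigma;\vp_u\vp_v}\le m_u\av{\sigma;\vp_v}+m_v\av{\sigma;\vp_u}$. Hence $\av\sigma$ decreases in $s$, and we may take $h_*=4\beta m_*$.
\end{proof}

\subsection{Mixing}
Let $\St_L=\Z\times\{0,\dots,L\}$. For a segment $I$ of $L$ sites in its bottom row, set
\[
\tau_L=J_{\St_L}(h_*\mathbf 1_I,\,h_*\mathbf 1_{\text{top row}}).
\]

\begin{lemma}\label{lem:screen}
Let $L$ be large and let $R$ be a rectangle with sides at most $NL$. Let $h,h'$ take values in $[0,L^{10}]$, with $h'$ supported in $R$ and $h$ supported at distance at least $3L$ from $R$. Then $J_D(h,h')\le C_N\tau_L$ for every $D$.
\end{lemma}
\begin{proof}
Let $R'$ be the $2L$-neighbourhood of $R$. Apply Lemma \ref{lem:cut} to the ghost of $h'$ and the edges that leave $R'$. This gives $J_D(h,h')\le J_{R'}(h_*\mathbf 1_{\partial R'},h')$. By Lemma \ref{lem:subadd}, we may split $\partial R'$ into $C_N$ straight segments of at most $L$ sites. For each segment, apply Lemma \ref{lem:cut} to its ghost and to the line parallel to it at depth $L$. What remains is part of a strip, and contributes at most $\tau_L$.
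\end{proof}

\begin{corollary}\label{cor:mix}
Let $L$ and the $L_i$ be large.
\begin{enumerate}[(a)]
\item Let $\sigma,\sigma'$ be spins, or ghosts with couplings at most $h_*$, in any subset of $\Z^2$. Suppose that they are separated by non-adjacent square annuli of thickness $4L_i$ and radius at most $10L_i$. Then
\[
\av{\sigma\sigma'}\le C\prod_i\tanh(C\tau_{L_i})+C\sum_iL_i^{-8}.
\]
\item Let $Z_0$ be the partition function of a rectangle of height at least $3L$ and width at most $NL$. Let $Z_1$ and $Z_2$ be those obtained by extending it by a given number of rows at one end and at both ends respectively. Then $Z_0Z_2\le2e^{C_N\tau_L}Z_1^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $D$ be one of the annuli, or the rectangle. Let $\eta$ and $\eta'$ be the fields induced on its two sides by the spins outside it. By Lemma \ref{lem:moment}, they are bounded by $L^{10}$ except with probability $CL^{-16}$.

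By FKG, $\log Z_D(\eta+\eta')$ has non-negative mixed derivatives. When the bound on the fields holds, every mixed second difference of this function is thus at most twice the one between the extreme fields. By Lemma \ref{lem:screen}, it is at most $C_N\tau_L$ in absolute value.

For (b), integrate $Z_D(\eta+\eta')Z_D(0)\le e^{C_N\tau_L}Z_D(\eta)Z_D(\eta')$ over the outside spins. For (a), condition on the configuration in each region between the annuli, up to a global sign in that region. These signs form an Ising chain with couplings $\frac12\log(Z_D(\eta+\eta')/Z_D(\eta-\eta'))$. This gives the product, and Cauchy--Schwarz deals with the exceptional events.
\end{proof}

\begin{lemma}\label{lem:tau}
We have $\inf_L\tau_L>0$.
\end{lemma}
\begin{proof}
Suppose that $\tau_L$ is small for some large $L$. Split the segment that defines $\tau_{20L}$ into twenty pieces, and surround each piece by translates of $\Lambda_{5L}\setminus\Lambda_L$ and $\Lambda_{10L}\setminus\Lambda_{6L}$. Lemma \ref{lem:subadd} and Corollary \ref{cor:mix}(a) give $\tau_{20L}\le C\tau_L^2+CL^{-8}$. By iteration, $\tau_n=O(n^{-2})$ along $n=20^kL$. Corollary \ref{cor:mix}(a) then gives $\av{\vp_0\vp_{10n}}_{\Z^2}=O(n^{-2})$, which contradicts \eqref{eq:simon}.
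\end{proof}

\section{Estimates in strips}
In $\St_L$, define
\[
G_L(t)=\av{\vp_{(0,0)}\vp_{(t,0)}},\quad K_L(t)=\av{\vp_{(0,0)}\vp_{(t,L)}},\quad S_L=\sum_{t\ge1}tG_L(t),\quad k_L=\sum_{t\in\Z}K_L(t).
\]
The transfer operator between columns is compact and positive definite. We normalise it and write it as $e^{-H}$, with $H\ge0$ and unit ground state $\Omega$. Let $1/\xi_L$ be the lowest eigenvalue of $H$ on odd functions. For $t\geq 0$, the functions $G_L\pm K_L$ are Laplace transforms of positive measures on $[1/\xi_L,\infty)$. In particular $G_L$ is decreasing and log-convex, and $K_L\le G_L$. Reflection positivity in the middle line gives $K_L(t)\le K_L(0)$.

\begin{proposition}\label{prop:strip}
For all $L\ge1$ and $t\ge0$:
\begin{enumerate}[(i)]
\item $\xi_L\le CL$;
\item $S_L\asymp L^2G(L)$, $\ k_L\asymp LG(L)$, $\ K_L(t)\le CG(L)$ and $G(t)\le G_L(t)+CG(L)$;
\item $G(L)\le C/L$;
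\item if $\ell\le L$ and $G(L)\le cG(\ell)$, then $\tau_L\le CL/\ell$.
\end{enumerate}
\end{proposition}

Since $S_L$ increases with $L$, (ii) implies
\begin{equation}\label{eq:doubling}
G(\ell)\le C(L/\ell)^2G(L)\qquad\text{for }\ell\le L .
\end{equation}
We apply Section \ref{sec:rep} to strips by taking limits of long rectangles. The walk between two given sites stays tight in this limit, by (W2) and exponential decay.

\subsection{The correlation length}
\begin{proof}[Proof of Proposition \ref{prop:strip}(i)]
By continuity of $\xi=\xi_L$ in $\beta$, it suffices to give a uniform bound for $\beta<\beta_c$. We may assume that $\xi\ge2$.

For even $A$ and $B$, \eqref{eq:switch} bounds $\av{\vp_A;\vp_B}$ by the sum of $\av{\vp_{A'}\vp_{B'}}\av{\vp_{A\setminus A'}\vp_{B\setminus B'}}$ over odd $A'\subset A$ and $B'\subset B$. Repeated sites are allowed here, and the inequality is classical \cite[Section 4.3]{GJ}. As polynomials are dense, every non-zero even eigenvalue of $H$ is at least $2/\xi$.

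Let $T$ be the transition operator of the Markov chain of columns. Let $\psi$ be a normalised odd eigenfunction with eigenvalue $e^{-1/\xi}$, and choose $t$ with $q=e^{-t/\xi}\in[\frac13,\frac23]$. Then
\[
q\le(|\psi|,T^t|\psi|)\le\|\psi\|_1^2+q^2,
\]
so $\|\psi\|_1^2\ge2/9$. With $n=\lceil\xi\rceil$, it follows that $(\sgn\psi,T^{3n}\sgn\psi)\ge c$. This correlation is at most the $\Psi_{\St_L}$-probability that a window of length $3n$ is crossed.

Let $Q$ be the operator obtained from $T^{3n}$ by inserting the indicator that the window is not crossed. Then $\|T^sQT^s\|\le1-c+2e^{-s/\xi}$. Take $s$ to be a large multiple of $n$. It follows that $k$ windows which start at distinct multiples of $n$ all fail with probability at most $e^{-ck}$.

A $3n\times n$ rectangle contains $N=\lfloor n/(L+2)\rfloor$ non-adjacent strips, and $\Psi_{\Z^2}$ dominates the product of their measures. So any $k$ such rectangles, based at distinct points of $2n\Z^2$, all fail to be crossed lengthwise with probability at most $e^{-cNk}$. The same holds after a rotation. If $N$ exceeds a constant, Peierls' argument shows that $\Psi_{\Z^2}$ percolates. This is impossible for $\beta<\beta_c$.
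\end{proof}

\subsection{Replacing a strong field by a weak one}

\begin{lemma}\label{lem:weak}
Let $\ell\le L$, and let $I$ be a segment of the bottom row of $\St_L$. Let $\sigma$ be a spin of the top row, or a ghost attached to the top row by $h_*$. Then
\[
\av\sigma_{h_*\mathbf 1_I}\le CS_\ell^{-1/2}\sum_{u\in I'}\av{\sigma\vp_u},
\]
where $I'$ is the set of bottom sites within distance $C\ell$ of $I$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $U$ and $V$ be adjacent bottom segments of $\St_\ell$ of length $C\ell$. Let $M_U$ and $M_V$ be the sums of their spins. By (i), we can choose $C$ so that $S_\ell/2\le\av{M_UM_V}\le S_\ell$. Let $h=c_0S_\ell^{-1/2}$ with $c_0$ small, and attach ghosts $\g_U$ and $\g_V$ to these segments with coupling $h$. We claim that $\av{\g_U\g_V}\ge c$.

Let $X$ be a ghost or a sum of spins. By the Lee--Yang theorem, the odd function $h\mapsto\av X_{h\mathbf 1_U}$ has non-negative real part for $\re h>0$. It therefore has the form $h\int(1+sh^2)^{-1}\dd\nu(s)$ with $\nu\ge0$; compare \cite{New}. Hence
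\[
\av X_{h\mathbf 1_U}\ge h\av{XM_U}+\tfrac{h^3}6U_4(X,M_U,M_U,M_U).
\]
Apply \eqref{eq:u4}, pairing $X$ with the middle one of the three sites. This gives
\begin{equation}\label{eq:LY}
\av X_{h\mathbf 1_U}\ge h\av{XM_U}\Big(1-2h^2\max_{v}\sum_{u\le v\le u'}\av{\vp_u\vp_{u'}}\Big),
\end{equation}
where $u,v,u'$ range over $U$.

Without ghosts the last sum is at most $CS_\ell$. Exchanging the roles of $U$ and $V$, and using GHS for the upper bound, we get $hS_\ell/4\le\av{\g_VM_U}\le hS_\ell$. With $\g_V$ attached, GHS bounds the last sum in \eqref{eq:LY} by $CS_\ell+\av{\g_VM_U}^2\le C'S_\ell$. Taking $X=\g_V$ now gives $\av{\g_U\g_V}\ge c_0^2/8$.

\textbf{Step 2.} Let $\Gamma'$ be the graph of the lemma, with a ghost $\g$ attached to $I'$ by \emph{weak} edges of coupling $h$. Let $\Gamma$ have, in addition, \emph{strong} edges of coupling $h_*$ from $\g$ to $I$. By \eqref{eq:switch} and GHS,
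\[
\av{\sigma\g}_\Gamma\,\PP^{\{\sigma,\g\},\emptyset}(\sigma\leftrightarrow\g\text{ in }\Gamma')=\av{\sigma\g}_{\Gamma'}\le h\sum_{u\in I'}\av{\sigma\vp_u}.
\]
It remains to bound the probability from below.

The first copy contains a walk $\gamma$ from $\sigma$ to $\g$. We may assume that it ends with a strong edge, at a site $z$. In the second copy, the number of edges from $\g$ to $\{u\le z\}$ is odd with probability $\kappa/(1+\kappa)$. Here $\kappa$ is the correlation of the two ghosts obtained by splitting $\g$ at $z$, and $\kappa\ge c$ by Step 1. On this event, some walk leaves $\g$ at a site $u\le z$ and ends either at the top ghost or through a site $v>z$. In the first case we are done. In the second, the walk meets $\gamma$ by planarity, and Lemma \ref{lem:link}(a) applies.
\end{proof}

Let $m_L$ be the magnetisation on one boundary row of $\St_L$ when the field $h_*$ acts on the other. The two cases of the lemma give
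\begin{equation}\label{eq:weak}
m_L\le Ck_LS_L^{-1/2},\qquad
\tanh J_{\St_L}(h_*\mathbf 1_I,h_*\mathbf 1_{\text{top row}})\le C\ell\,m_LS_\ell^{-1/2}\quad\text{if }|I|=\ell .
\end{equation}
Taking $\ell=L$ and using Lemma \ref{lem:tau}, we obtain
\begin{equation}\label{eq:klower}
k_L\ge cS_L/L .
\end{equation}

\subsection{Comparing the two directions}

\begin{lemma}\label{lem:iso}
For $L\ge8$ and $s=\lfloor L/8\rfloor$, we have $K_L(0)\le CG_L(s)$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the walk from $u=(0,0)$ to $v=(0,L)$. Call it \emph{wide} if it reaches horizontal distance $s$.

Suppose that $\gamma$ is wide with probability at least $1/2$. Let $\gamma'$ be the walk of a second copy from $(s,0)$ to $(s,L)$. Let $X$ and $X'$ be the unions of $\gamma$ and $\gamma'$ with their mirror images in the vertical lines through $0$ and $s$ respectively. If $\gamma$ is wide, then $X$ meets $X'$. Otherwise $X'$ would separate $X$ from its mirror image in the vertical line through $s$, although $X$ touches that line. Each walk has a symmetric law, so $\gamma$ meets $\gamma'$ with probability at least $1/8$. Lemma \ref{lem:link}(a) and \eqref{eq:switch} give $cK_L(0)^2\le G_L(s)^2$.

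In the other case, (W1) gives $K_L(0)\le2\av{\vp_u\vp_v}_\square$. Here $\square\subset\St_L$ is a square of side $L$ whose vertical axis lies about $L/4$ to the left of $u$. One diagonal reflection maps $v$ to a point $v'$ of the left side, and $v'$ lies on the same side of the mirror as $u$. Let $\theta$ be the reflection in the vertical axis. By MMS, reflection positivity and symmetry,
\[
\av{\vp_u\vp_v}_\square^2\le\av{\vp_u\vp_{v'}}_\square^2\le\av{\vp_u\vp_{\theta u}}_\square\av{\vp_{v'}\vp_{\theta v'}}_\square\le G_L(s)\av{\vp_u\vp_v}_\square.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strip}(ii)--(iv)]
We may assume that $L$ is large.

(ii) By (i), Lemma \ref{lem:iso} and $K_L\le G_L$, we have $k_L\le CLG_L(s)$. Together with \eqref{eq:klower}, this gives
\[
cL^2G_L(\lfloor s/2\rfloor)\le S_L\le CLk_L\le C'L^2G_L(s).
\]
Log-convexity now gives $G_L(L)\asymp G_L(s)$. So $S_L\asymp L^2G_L(L)$ and $k_L\asymp LG_L(L)$. By \eqref{eq:weak}, $m_L^2\le CS_L/L^2$.

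It remains to compare $G_L$ with $G$. In $\HH$, condition on the spins above $\St_L$. They induce a field $\eta$ on its top row. By Ginibre, GHS and Lemma \ref{lem:cut},
\[
\av{\vp_0\vp_t}_\eta\le G_L(t)+\av{\vp_0}_{|\eta|}\av{\vp_t}_{|\eta|},\qquad
\av{\vp_0}_{|\eta|}\le m_{\lfloor L/2\rfloor}+\sum_u(|\eta_u|-L)_+K_L(u).
\]
By Lemma \ref{lem:moment}, the last sum has root mean square at most $Ck_L/L$. Thus $G(t)\le G_L(t)+CG_L(L)$, and (ii) follows.

(iii) In $\St_{L+1}$, raise the horizontal couplings of the top row from $0$ to $\beta$. Along the way, let $K$ be the correlation between the bottom and the top, and let $f=K*K$. By \eqref{eq:step}, $K\ge cK_L$. By \eqref{eq:u4}, the derivative of $\av{\vp_0\vp_t}$ is at least
\[
\sum_u\big[K(u)K(t-u-1)-K(u+1)K(t-u)\big]=f(t-1)-f(t+1).
\]
Since $\sum_{t\ge1}t\,(f(t-1)-f(t+1))=\sum_{t\in\Z}f(t)$, we get $S_{L+1}-S_L\ge ck_L^2$. By (ii), this gives $1/S_L-1/S_{L+1}\ge c/L^2$. Summing from $L$ to infinity, we obtain $S_L\le CL$.

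(iv) By (ii), the second bound in \eqref{eq:weak} is at most $C\sqrt{G(L)/G(\ell)}\le1/2$. Now apply Lemma \ref{lem:subadd}.
\end{proof}

\section{Proof of Theorem \ref{thm:pf}}

\subsection{Loops around a point}
By Proposition \ref{prop:strip}(iii), for a large fixed $N$ there are infinitely many $\ell$ with $G(N\ell)\le cG(\ell)$. So $\liminf\tau_L<\infty$ by (iv), and Corollary \ref{cor:mix}(a) gives
\begin{equation}\label{eq:decay}
\av{\vp_0\vp_n}_{\Z^2}\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:loops}
For all $k$ and $\eps>0$ there is $\rho$ such that the following holds in every finite $D\supset\Lambda_\rho$. With probability at least $1-\eps$, the sourceless configuration has $k$ loops that wind around a given face at the origin and lie in distinct connected components of its trace.
\end{lemma}
\begin{proof}
By \eqref{eq:decay}, all clusters of $\Psi_{\Z^2}$ are finite. By \eqref{eq:decay} and FKG the spin measure is mixing, so $\Psi_{\Z^2}$ is ergodic.

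By \eqref{eq:simon}, the sequence $n^{3/2}\av{\vp_0\vp_n}_{\Z^2}$ reaches a new maximum infinitely often. For such an $n$, let $M$ and $M'$ be the sums of the spins in $\Lambda_{n/10}$ and in its translate by $(\lfloor n/2\rfloor,0)$. MMS gives $\av{MM'}\ge c\av{M^2}$. The two boxes are therefore connected with probability at least $\av{MM'}^2/\av{M^2M'^2}\ge c$, by the Gaussian inequality.

For an invariant, positively associated percolation on $\Z^2$, a lower bound on short crossings of rectangles implies one on long crossings \cite{KST}. So there are circuits at arbitrarily large scales with probability at least $c$. By ergodicity, almost surely infinitely many distinct finite clusters surround the origin. By local convergence, with high probability there are as many as we like under $\Psi_D$ once $\rho$ is large.

Given $r$, the current can be coupled with the FK configuration so that its trace is open and its odd edges form a uniform even subgraph \cite{GrJ,LuW}. Each surrounding cluster then has odd flux around the face with probability $1/2$, independently of the others. In that case it contains a loop with odd winding number.
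\end{proof}

\subsection{The Pfaffian relations}
We prove a version for rectangles, which we will need in Part \ref{part:2}.

\begin{proposition}\label{prop:pf}
Fix $n$ and $\delta>0$. Let $R$ be a rectangle, possibly unbounded. Let $A=\{x_1,\dots,x_{2n}\}$ lie in cyclic order on its horizontal sides, at distance at least $\delta\operatorname{diam}A$ from its vertical sides. As the height of $R$ and all the distances $|x_i-x_j|$ tend to infinity,
\[
\av{\vp_A}_R=\Pf[\av{\vp_{x_i}\vp_{x_j}}_R]+o\big(\Hf[G(|x_i-x_j|)]\big).
\]
\end{proposition}

Theorem \ref{thm:pf} follows, since in $\HH$ each term of the hafnian is at most $\av{\vp_A}_\HH$.

\begin{proof}
It suffices to prove this uniformly for finite $R$. By Proposition \ref{prop:strip}(ii), $\av{\vp_x\vp_y}_R\le CG(|x-y|)$ for $x,y$ on the horizontal sides. So $\av{\vp_A}_R$ is at most a constant times the hafnian.

\textbf{Step 1: reduction to crossings.} By \eqref{eq:switch},
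\[
\sum_{j\ge2}(-1)^j\av{\vp_{x_1}\vp_{x_j}}\av{\vp_{A\setminus\{x_1,x_j\}}}=\av{\vp_A}\,\EE^{A,\emptyset}\Big[\sum_{j\ge2}(-1)^j\mathbf 1(x_1\leftrightarrow x_j)\Big].
\]
The walks of the first copy pair up $A$. Suppose that any two walks with interlaced endpoints are connected in the diagram. The sources connected to $x_1$ then form a union of components of the interlacement graph. In each component the indices alternate in parity, because the sources in every gap are paired among themselves. The last sum therefore equals $1$.

By induction on $n$, it is enough to bound the weight of the following event: two walks $\gamma$ from $x$ to $y$ and $\gamma'$ from $x'$ to $y'$, with interlaced endpoints, are not connected.

\textbf{Step 2: crossings in the bulk.} Condition on $\gamma$ and $\gamma'$, and suppose that they share a site $z$ at distance at least $\rho$ from $\partial R$. The second copy is independent and sourceless. A loop that winds around a face at $z$ meets both walks.

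Let $\cW'$ be the family of loops that visit $\gamma'$. By Lemma \ref{lem:loops}, with probability at least $1-\eps$, at least $k$ components of its trace meet $\gamma$. Choose a site of $\gamma$ in each of them and apply Lemma \ref{lem:link}(b). Except with probability $e^{-ck}$, either $\gamma$ is linked to $\gamma'$, or the loops linked to $\gamma$ visit at least $ck$ sites of $\gamma'$. Now apply Lemma \ref{lem:link}(c) with the roles of the walks exchanged. Altogether, the two walks are connected except with probability $\eps+2e^{-ck}$. This can be made arbitrarily small by taking $\rho$ large.

\textbf{Step 3: crossings near the boundary.} Fix $\rho$. We call the set of sites at distance less than $\rho$ from $\partial R$ the \emph{layer}. We claim that, for $z$ in the layer at distance at least $d$ from $x_i$ and $x_j$,
\begin{equation}\label{eq:visit}
\av{\vp_{x_i}\vp_z}\av{\vp_z\vp_{x_j}}\le\eps_d\,G(|x_i-x_j|),\qquad\text{where }\eps_d\to0\text{ as }d\to\infty .
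\end{equation}
Here $d$ is at most the minimal distance between the sources. By \eqref{eq:step}, we may move $z$ to $\partial R$ at a cost $C^\rho$. If $z$ is on a horizontal side, the claim follows from \eqref{eq:doubling} and $G(d)\to0$. If $z$ is on a vertical side, at horizontal distance $e$ from $x_i$, reflection positivity in the half-plane gives $\av{\vp_{x_i}\vp_z}^2\le G(e)\av{\vp_0\vp_e}_{\Z^2}$. The claim then follows from \eqref{eq:doubling} and \eqref{eq:decay}.

Fix a large $d>2\rho$. By (W2) and \eqref{eq:visit}, applied with half the minimal distance in place of $d$, we may discard the event that $\gamma$ visits the layer within distance $2d$ of $x'$ or $y'$. Removing these two pieces cuts the layer into two parts, one containing $x$ and one containing $y$. Some excursion of $\gamma$ out of the layer goes from one part to the other. Take the first such excursion, and join its ends to $\partial R$ by straight segments. The resulting path separates $x'$ from $y'$.

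If the two walks share no site outside the layer, then $\gamma'$ must visit one of these two segments, and the segments are determined by $\gamma$. By (W2) and \eqref{eq:visit}, this event has weight at most $C\rho\,\eps_d$ times the hafnian. To finish, let $d\to\infty$ and then $\rho\to\infty$.
\end{proof}

\part{The scaling limit}\label{part:2}

By \eqref{eq:doubling}, any sequence of powers of two $L\to\infty$ has a subsequence along which $G(tL)/G(L)$ converges to a function $\sG(t)$ on $(0,\infty)$. Our aim is the following.

\begin{proposition}\label{prop:rigid}
If $\sG(0+)=\infty$, then $\sG(t)=1/t$.
\end{proposition}

Fix such a subsequence. From now on, lengths are measured in units of $L$ and spins are divided by $\sqrt{G(L)}$. Sides of rectangles and coordinates of points are dyadic rationals. After a further extraction, the two-point functions that we use converge. We write $\sC_R(x,y)$ for the limit in a rectangle $R$. Such a function is called holomorphic on a complex domain if it is the restriction of a holomorphic function there. By Proposition \ref{prop:strip}(iv) and $\sG(0+)=\infty$,
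\begin{equation}\label{eq:taubounded}
\tau_{bL}\text{ stays bounded, for every }b>0 .
\end{equation}

For the strip of width $b$, the limits of $G_{bL}$ and $K_{bL}$ have the form
\[
\sG_b(t)=\int e^{-Et}\dd\rho_b(E),\qquad\sK_b(\pm t)=\int e^{-Et}\dd\kappa_b(E)\qquad(t>0),
\]
where $|\kappa_b|\le\rho_b$ are measures on $[c/b,\infty)$. Proposition \ref{prop:strip} gives, with constants independent of $b$,
\begin{equation}\label{eq:limitbounds}
\int_0^\infty t\,\sG_b(t)\dd t\le Cb^2\sG(b),\qquad\sk_b:=\int_\R\sK_b\asymp b\,\sG(b),\qquad0\le\sG-\sG_b\le C\sG(b).
\end{equation}
In particular $t\,\sG(t)$ is integrable at $0$, so $b^2\sG(b)\to0$ as $b\to0$.

\section{Analytic continuation}

\subsection{Changing the domain behind a mirror}
Let $R_1$ and $R_2$ be rectangles, possibly half-infinite, that have a finite side in common and lie on the same side of it. Let $\theta$ be the reflection in that side, and let $R_{ij}=R_i\cup\theta R_j$. We consider points of $R_i$ that lie on the horizontal sides of $R_{ii}$, away from the mirror and the corners. By reflection positivity, there are vectors $\Phi_i(x)$ in a Hilbert space such that
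\[
(\Phi_i(x),\Phi_i(y))=\sC_{R_{ii}}(x,\theta y).
\]

\begin{lemma}\label{lem:mirror}
\begin{enumerate}[(a)]
\item The function $\sC_{R_{12}}(x,\theta y)$ is a bounded bilinear form of $\Phi_1(x)$ and $\Phi_2(y)$.
\item For $x$ before $y$ along the boundary, $\sC_{R_{12}}(x,y)-\sC_{R_{11}}(x,y)$ is a bounded antisymmetric bilinear form of $\Phi_1(x)$ and $\Phi_1(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_i$ depend on the spins in $R_i$. Cauchy--Schwarz in the spins on the mirror gives
\[
\av{F_1\,\theta F_2}_{R_{12}}^2\le\frac{Z_{R_{11}}Z_{R_{22}}}{Z_{R_{12}}^2}\av{F_1\,\theta F_1}_{R_{11}}\av{F_2\,\theta F_2}_{R_{22}}.
\]
The ratio stays bounded by Corollary \ref{cor:mix}(b) and \eqref{eq:taubounded}. Taking $F_1$ and $F_2$ linear gives (a).

For (b), take $F_2=1$, and let $F_1$ be a linear combination of the variables $\vp_x\vp_y-\av{\vp_x\vp_y}_{R_{11}}$. By Proposition \ref{prop:pf}, $\av{\vp_x\vp_y;\vp_{\theta x'}\vp_{\theta y'}}_{R_{11}}$ converges to
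\[
(\Phi_1(x),\Phi_1(x'))(\Phi_1(y),\Phi_1(y'))-(\Phi_1(x),\Phi_1(y'))(\Phi_1(y),\Phi_1(x')).
\]
This is the inner product of $\Phi_1(x)\wedge\Phi_1(y)$ and $\Phi_1(x')\wedge\Phi_1(y')$. The difference in (b) is therefore a bounded linear functional of $\Phi_1(x)\wedge\Phi_1(y)$.
\end{proof}

We will combine this lemma with a standard fact. Let $W\subset\mathbb C$ be open, convex and symmetric about the real axis. If the Gram kernel $(\Phi(s),\Phi(t))$ is holomorphic on $W\times W$, then $\Phi$ is holomorphic on $W$. Indeed, Cauchy's estimates for the kernel make the Taylor series of $\Phi$ converge on any disc in $W$ centred at a point already reached.

\subsection{Changing the length}
In the strip of width $b$, let $\Omega_0$ be the vector that represents a free vertical side. Let $\vp$ be a spin on the top or bottom row, and let $\vp_y$ be any spin of the column. We claim that for every $\eps>0$, uniformly along the subsequence,
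\begin{equation}\label{eq:operator}
\|e^{-\eps H}\vp\,e^{-\eps H}\|\le C_{\eps,b},\qquad\|e^{-\eps H}\Omega_0\|+\|e^{-\eps H}\vp_y\Omega_0\|\le C_{\eps,b}\,(\Omega,\Omega_0).
\end{equation}
To see the first bound, call the operator $O$. The Gaussian inequality gives
\[
(\vp_A\Omega,O^{2n}\vp_A\Omega)\le C_{A,L}\Big(2\sum_{j\ge1}G_{bL}(2j\eps L)/G(L)\Big)^n ,
\]
and the sum is bounded by Proposition \ref{prop:strip}(ii). As $O$ is self-adjoint and the vectors $\vp_A\Omega$ span a dense subspace, this bounds $\|O\|$. The bound on $e^{-\eps H}\Omega_0$ is Corollary \ref{cor:mix}(b), with an extension whose length tends to infinity. Inserting $\vp_y$ multiplies the squared norm by at most $K_{2\eps L}(0)/G(L)$, which is bounded.

By \eqref{eq:operator}, the transfer operator formula for a two-point function stays bounded when the horizontal gaps become complex with positive real parts. Its limit is therefore holomorphic in those gaps.

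\begin{lemma}\label{lem:length}
Let $R=[0,a]\times[0,b]$ and $W=\{0<\re s<a/2\}$. The functions
\[
\sC_R((s,0),(t,b))-\sK_b(t-s)\qquad\text{and}\qquad\sC_R((s,0),(t,0))-\sG_b(t-s)\quad(s<t)
\]
are holomorphic on $W\times W$, and the extension of the second is antisymmetric.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:mirror}(b) twice, with vertical mirrors. The mirror at $a/2$ compares $R_{11}=R$ with the half-strip $R_{12}=[0,\infty)\times[0,b]$. A mirror at a small $\eps>0$ compares the full strip with the same half-strip. In both cases the Gram kernels are holomorphic for all imaginary parts, by \eqref{eq:operator}. So are the vectors $\Phi_1$.
\end{proof}

\subsection{Changing the width}
Let $w(b)\in[0,\infty]$ be the largest $w$ such that $\sK_b$ is holomorphic on $\{|\im t|<w\}$. Note that $\sK_b$ is always holomorphic on the half-planes $\pm\re t>0$, and that it decays exponentially in $|\re t|$ there. So $w(b)$ is also the exponential rate of decay of the Fourier transform of $\sK_b$.

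The next proof uses coordinate and diagonal mirrors together. That idea is not ours; it is used to prove rotational invariance in \cite{Qiu}.

\begin{lemma}\label{lem:width}
\begin{enumerate}[(a)]
\item $w(b)\ge cb$.
\item $w\big(\frac{b_1+b_2}2\big)\ge\frac12(w(b_1)+w(b_2))$.
\item If $b>b'/2$, then $\sG_b-\sG_{b'}$ extends to an odd holomorphic function on $\{|\im t|<w(b')\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In the square $R=[0,b]^2$, let $Q(s,t)=\sC_R((s,0),(0,t))$. By \eqref{eq:operator}, this is holomorphic in $s$ on $\{0<\re s<b\}$, with bounds uniform in $t$. By symmetry, the same holds with $s$ and $t$ exchanged. The cross theorem for separately holomorphic functions \cite{JP} shows that $Q$ is holomorphic on the complex $cb$-neighbourhood of $[b/4,3b/4]^2$, with $c$ universal.

By reflection positivity in the diagonal, $Q$ is the Gram kernel of vectors attached to the points of the bottom side. These vectors are therefore holomorphic, and so are the vectors attached to the right side. The inner product of a bottom vector and a right vector is $\sC_R((s,0),(t,b))$, which is thus holomorphic within distance $cb$ of $(b/4,b/4)$. By Lemma \ref{lem:length}, $\sK_b$ is holomorphic on $\{|t|<cb\}$.

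(b) and (c). Use a horizontal mirror and rectangles of length $1$. If $R_{ii}$ has height $b_i$, Lemma \ref{lem:length} shows that the vectors $\Phi_i$ of the bottom points are holomorphic on
\[
W_i=\{0<\re s<\tfrac12,\ |\im s|<w(b_i)/2\}.
\]
Lemmas \ref{lem:mirror}(a) and \ref{lem:length} show that $\sK_{(b_1+b_2)/2}(t-s)$ is holomorphic on $W_1\times W_2$. This proves (b).

For (c), take $b_1=b'$ and $b_2=2b-b'$. By Lemmas \ref{lem:mirror}(b) and \ref{lem:length}, $(\sG_b-\sG_{b'})(t-s)$ agrees for $s<t$ with an antisymmetric holomorphic function on $W_1\times W_1$. Evaluate it at $s=\frac14-\frac u2$ and $t=\frac14+\frac u2$ to obtain the extension across the imaginary axis.
\end{proof}

Define the Herglotz function
\[
q_b(z)=\int\Big(\frac1{E-z}-\frac1{E+z}\Big)\dd\rho_b(E),\qquad\text{so that}\qquad q_b(iy)=2i\int_0^\infty\sG_b(t)\sin(yt)\dd t .
\]
The integrals converge by \eqref{eq:limitbounds}. Apply Lemma \ref{lem:width}(c) with $b'=3b/2$ and shift the contour. For all $b_1,b_2\ge b$ and $\eps>0$, this gives
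\begin{equation}\label{eq:close}
q_{b_1}(iy)-q_{b_2}(iy)=O\big(e^{-(w(3b/2)-\eps)y}\big)\qquad\text{as }y\to\infty .
\end{equation}
We will see in \eqref{eq:totals} that $w$ is finite.

\section{The canonical system of a strip}
In this section $b$ is fixed, and we drop it from $\rho_b$, $\kappa_b$, $q_b$ and $\sk_b$.

\subsection{Total positivity}

\begin{lemma}\label{lem:tp}
If $x_1,\dots,x_n,y_n,\dots,y_1$ lie in cyclic order on the boundary of the strip, then $\det[\sC(x_i,y_j)]\ge0$.
\end{lemma}
\begin{proof}
Let $M$ be the antisymmetric matrix of limiting correlations of the $2n$ points. Apply \eqref{eq:pos}, where $B$ consists of the $x_i$ and $y_i$ with $i$ even and $A$ consists of the other points. By Proposition \ref{prop:pf},
\[
\sum_I(-1)^{|I\cap B|}\Pf M_I\,\Pf M_{I^c}\ge0 .
\]
By the formula for the Pfaffian of a sum, the left side is $\Pf(M-DMD)$, where $D$ is diagonal with entries $-1$ on the $x_i$ and $1$ on the $y_i$. This equals $2^n\det[\sC(x_i,y_j)]$.
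\end{proof}

In particular, all minors $\det[\sK_b(s_i-t_j)]$ with increasing $s_i$ and $t_j$ are non-negative. Schoenberg's theorem \cite{Sch} says that the two-sided Laplace transform of such an integrable function is, near $0$, the reciprocal of a real entire function $\sA$ with only real zeros. Thus
\begin{equation}\label{eq:A}
\frac1{\sA(z)}=\sk+\int\Big(\frac1{E-z}+\frac1{E+z}-\frac2E\Big)\dd\kappa(E).
\end{equation}
Since $|\kappa|\le\rho$, we have $|\im(1/\sA)|\le\im q$ in the upper half-plane.

\begin{lemma}\label{lem:entire}
The functions $\sB=q\sA$ and $\sD=(1-\sB^2)/\sA$ are entire.
\end{lemma}
\begin{proof}
By \eqref{eq:A}, the zeros $\pm E_0,\pm E_1,\dots$ of $\sA$ are simple, where $0<E_0<E_1<\cdots$. Moreover $\kappa=\sum_j\kappa_j\delta_{E_j}$ with every $\kappa_j\ne0$. There are infinitely many zeros, because $\sK_b$ is analytic at $0$. We must show that $\rho=|\kappa|$.

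Cut the strip along the vertical axis. On each side, order the boundary points as follows: first the bottom points by increasing distance from the axis, then the top points by decreasing distance. By Lemma \ref{lem:tp}, the correlations between the two sides form a kernel with non-negative minors. Below, points are labelled by their distance from the axis.

\textbf{Step 1: $\rho$ is carried by the $E_j$.} As rows, take the bottom points $s,s+1,\dots,s+n$. As columns, take the bottom point $s$ and the top points $p+n-1,\dots,p$. Expand the determinant along the first column. The cofactors alternate in sign and form a vector orthogonal to the other columns. As $p\to\infty$, the span of those columns converges to the span of the vectors $(e^{-E_ji})_{0\le i\le n}$ with $j<n$. So the normalised cofactors converge to a positive multiple of the coefficients of $\prod_{j<n}(1-e^{E_j}X)$. Therefore
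\[
\int\prod_{j<n}(1-e^{E_j-E})\,e^{-2Es}\dd\rho(E)\ge0\qquad\text{for all }s>0 .
\]
Suppose inductively that $\rho$ charges only $E_0,\dots,E_{n-2}$ in $[0,E_{n-2}]$, with the convention $E_{-1}=0$. The integrand vanishes at those points and is negative on $(E_{n-2},E_{n-1})$. Letting $s\to\infty$ shows that $\rho$ does not charge this interval. Hence $\rho=\sum_j\rho_j\delta_{E_j}$.

\textbf{Step 2: $\rho_j=|\kappa_j|$.} Keep the same columns. As rows, take the bottom points $p,\dots,p+n-1$ and the top point $s$. The $n\times n$ block formed by the distant points has positive determinant for large $p$. Its Schur complement therefore has the sign $(-1)^n$, or vanishes.

To compute it, use the basis $(e^{-E_j(p+i)})_{0\le i<n}$, $j<n$, for the distant rows and columns. In this basis the contribution of the modes $j\ge n$ vanishes as $p\to\infty$. The block tends to $\diag(\kappa_j)$, and the two bordering vectors tend to $(\rho_je^{-E_js})_{j<n}$. We obtain
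\[
(-1)^n\Big(\sum_j\kappa_je^{-2E_js}-\sum_{j<n}\frac{\rho_j^2}{\kappa_j}e^{-2E_js}\Big)\ge0\qquad\text{for all }n\text{ and }s .
\]
Suppose that $m$ is the first index with $\rho_m\ne|\kappa_m|$. For large $s$, the bracket has the strict sign of $-\kappa_m$ both for $n=m+1$ and for $n=m+2$. This is a contradiction.
\end{proof}

\subsection{Canonical systems}
Let $\sJ=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. A \emph{Hamiltonian} is a locally integrable function $\mathcal H(x)$ whose values are non-zero, real, positive semidefinite $2\times2$ matrices. Its \emph{monodromy} solves $\partial_x\sW\,\sJ=z\sW\mathcal H$ and equals the identity at $x=0$. On a half-line with $\int\operatorname{tr}\mathcal H=\infty$, the \emph{Weyl function} is $\lim_{x\to\infty}\sW_{12}/\sW_{22}$. We call $u(x)=\int_0^x\sqrt{\det\mathcal H}$ the \emph{depth} of $x$. We use three theorems.
\begin{enumerate}[(C1)]
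\item Let $\sW(z)$ be a real entire matrix with $\sW(0)=I$ and $\det\sW=1$, such that $(\sW\sJ\sW^*-\sJ)/i\ge0$ for $\im z>0$. Then $\sW$ is the monodromy of a Hamiltonian on a compact interval, which is unique up to reparametrisation \cite{dB,Rem}.
\item The total depth of that Hamiltonian is $\lim_{y\to\infty}y^{-1}\log|\sW_{22}(iy)|$ \cite{dB,Rem}.
\item Suppose that two Weyl functions differ at $z=iy$ by $O(e^{-(2u-\eps)y})$ for every $\eps>0$. Then the parts of their Hamiltonians at depth less than $u$ agree up to reparametrisation \cite{LW}.
\end{enumerate}

Set
\[
\mathsf M=\begin{pmatrix}\sD&\sB\\-\sB&\sA\end{pmatrix},\qquad\Delta=\mathsf M(0)=\diag(\sk,1/\sk),\qquad\sW=\mathsf M\Delta^{-1}.
\]
If $(v_1',v_2')=(v_1,v_2)\mathsf M$, then $v_2=v_2'/\sA-qv_1$ and $v_1'=v_1/\sA-qv_2'$. Hence, for $\im z>0$,
\[
\im(v_2'\bar v_1')-\im(v_2\bar v_1)=\im q\,(|v_1|^2+|v_2'|^2)-2\im(1/\sA)\re(v_1\bar v_2')\ge0 .
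\]
So (C1) applies to $\sW$ and gives a Hamiltonian $\mathcal H_b$. Since $1/\sA(iy)$ is the Fourier transform of $\sK_b$, its total depth is $w(b)$ by (C2).

Let $\Sigma=\diag(1,-1)$. Since $\Sigma\sW(-z)\Sigma=\sW(z)$, uniqueness shows that $\mathcal H_b$ is diagonal. Writing $\mathcal H_b\dd x=\diag(\mathrm dX,\mathrm dY)$, the equation becomes
\[
\mathrm d\sW=z\,\sW\begin{pmatrix}0&\mathrm dX\\-\mathrm dY&0\end{pmatrix}.
\]
If we continue $\mathcal H_b$ by $\diag(0,1)$ to a half-line, its Weyl function is $\sB/\sA=q_b$.

Let $\mu_b$ and $\nu_b$ be the images of $\mathrm dX$ and $\mathrm dY$ under the depth. These are measures on $[0,w(b)]$, and the densities of their absolutely continuous parts have product $1$. Their masses can be read from $\sW'(0)$ and are $q_b'(0)$ and $q_b'(0)/\sk_b^2$. By \eqref{eq:limitbounds} and Cauchy--Schwarz,
\begin{equation}\label{eq:totals}
\|\mu_b\|\le Cb^2\sG(b),\qquad\|\nu_b\|\le C/\sG(b),\qquad w(b)\le Cb .
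\end{equation}

Finally, $\mathsf M=\Sigma\mathsf M^{\mathsf T}\Sigma$, so $\sW=\Delta\,\Sigma\sW^{\mathsf T}\Sigma\,\Delta^{-1}$. The right side is the monodromy of $\diag(\sk^2\mathrm dY,\sk^{-2}\mathrm dX)$ run backwards. By uniqueness,
\begin{equation}\label{eq:palindrome}
\mu_b\text{ is the image of }\sk_b^2\,\nu_b\text{ under }u\mapsto w(b)-u .
\end{equation}

\section{Proof of Theorem \ref{thm:limit}}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By Lemma \ref{lem:width} and \eqref{eq:totals}, $w$ is midpoint concave and $w(b)\asymp b$. It therefore extends to a continuous, concave and strictly increasing bijection of $(0,\infty)$.

By \eqref{eq:close} and (C3), there are measures $\mu$ and $\nu$ on $[0,\infty)$ such that, for every $b$,
\[
\mu_b=\mu\quad\text{and}\quad\nu_b=\nu\qquad\text{on }\big[0,\tfrac12w(3b/2)\big).
\]
This interval extends strictly beyond the midpoint $w(b)/2$. Letting $b\to0$ in \eqref{eq:totals} shows that neither measure has an atom at $0$. For $\nu$, this uses $\sG(0+)=\infty$.

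By \eqref{eq:palindrome}, in a neighbourhood of $w(b)/2$ the measure $\mu$ is a multiple of the reflection of $\nu$ about that point. The size of the neighbourhood is locally bounded below, and the points $w(b)/2$ are dense. Compose the reflections about two nearby points. We find that, near any point of $(0,\infty)$, a dense set of small translations maps $\mu$ to multiples of itself. By mollification, $\mu$ has locally, and hence globally, an exponential density. The same then holds for $\nu$. So there are $\lambda>0$ and $m\in\R$ such that
\[
\mathrm d\mu=\lambda e^{2mu}\dd u,\qquad\mathrm d\nu=\lambda^{-1}e^{-2mu}\dd u .
\]
Inserting this into \eqref{eq:palindrome} gives $\sk_b=\lambda e^{mw(b)}$. On the other hand, \eqref{eq:doubling} and \eqref{eq:limitbounds} give $c/b\le\sk_b\le Cb$ for $b\ge1$. Hence $m=0$ and $\sk_b=\lambda$. In particular $\sG(b)\le C\lambda/b$.

Using \eqref{eq:palindrome} on the second half of the interval, we conclude that $\mathcal H_b=\diag(\lambda,1/\lambda)$ on all of $[0,w(b)]$. Therefore $q_b(z)=\lambda\tan(w(b)z)$, which means that
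\begin{equation}\label{eq:sinh}
\sG_b(t)=\frac{\lambda}{2w(b)\sinh\big(\pi t/2w(b)\big)}.
\end{equation}
Let $b\to\infty$ and use \eqref{eq:limitbounds} to get $\sG(t)=\lambda/(\pi t)$. Since $\sG(1)=1$, this is $1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
It remains to remove the assumption $\sG(0+)=\infty$. Let $a_n=G(2^n)/G(2^{n+1})$.

By Proposition \ref{prop:strip}(iii), the sequence $2^{n/2}G(2^n)$ reaches a new minimum infinitely often. Any limit along such scales satisfies $\sG(2^{-j})\ge2^{j/2}$, so it equals $1/t$ by Proposition \ref{prop:rigid}. Hence there are arbitrarily long runs of integers $n$ with $a_n>3/2$.

Suppose that $a_n\le3/2$ infinitely often. Choose $n_k$ with $a_{n_k}\le3/2$ that directly follows such a run of length at least $k$. A limit along $L=2^{n_k}$ has $\sG(0+)=\infty$ and $\sG(2)\ge2/3$, which contradicts Proposition \ref{prop:rigid}.

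So $a_n>3/2$ for all large $n$, and Proposition \ref{prop:rigid} applies to every subsequence. Thus $G(tL)/G(L)\to1/t$ along the powers of two. By monotonicity the convergence is locally uniform in $t$, so it holds along all $L$. Theorem \ref{thm:pf} now gives the limit of every correlation function. The exponent follows from $a_n\to2$, and the bound $G(L)\le C/L$ is Proposition \ref{prop:strip}(iii).
\end{proof}

\begin{remark}
Formula \eqref{eq:sinh} is the conformal image of $1/t$ in a strip of width $w(b)$. One expects that $w(b)=b$. We have only shown that $w(b)\asymp b$.
\end{remark}

\begin{thebibliography}{GKPPS}
\small
\bibitem[ABF]{ABF} M.~Aizenman, D.~Barsky and R.~Fern\'andez, The phase transition in a general class of Ising-type models is sharp, \emph{J. Stat. Phys.} 47 (1987).
\bibitem[ADTW]{ADTW} M.~Aizenman, H.~Duminil-Copin, V.~Tassion and S.~Warzel, Emergent planarity in two-dimensional Ising models with finite-range interactions, \emph{Invent. Math.} 216 (2019).
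\bibitem[BFS]{BFS} D.~Brydges, J.~Fr\"ohlich and T.~Spencer, The random walk representation of classical spin systems and correlation inequalities, \emph{Comm. Math. Phys.} 83 (1982).
\bibitem[BK]{BK} R.~Burton and M.~Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989).
\bibitem[CGG]{CGG} G.~Cava, A.~Giuliani and R.~Greenblatt, The scaling limit of boundary spin correlations in non-integrable Ising models, \emph{J. Math. Phys.} 66 (2025).
\bibitem[dB]{dB} L.~de Branges, \emph{Hilbert spaces of entire functions}, Prentice-Hall, 1968.
\bibitem[EHL]{EHL} D.~van Engelenburg, L.~Heeney and M.~Lis, Double cluster swapping for spin models: Pfaffian relations and sharpness, arXiv:2609.01362.
\bibitem[GBK]{GBK} J.~Groeneveld, R.~Boel and P.~Kasteleyn, Correlation-function identities for general planar Ising systems, \emph{Physica A} 93 (1978).
\bibitem[GGM]{GGM} A.~Giuliani, R.~Greenblatt and V.~Mastropietro, The scaling limit of the energy correlations in non-integrable Ising models, \emph{J. Math. Phys.} 53 (2012).
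\bibitem[GJ]{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum physics: a functional integral point of view}, 2nd ed., Springer, 1987.
\bibitem[GKPPS]{GKPPS} T.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo, Supercritical sharpness for the random cluster representation of real-valued spin models, arXiv:2608.18045.
\bibitem[GPPS1]{GPPS} T.~Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo, Random tangled currents for $\vp^4$: translation invariant Gibbs measures and continuity of the phase transition, arXiv:2211.00319.
\bibitem[GPPS2]{GPPS2} T.~Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo, The supercritical phase of the $\vp^4$ model is well behaved, arXiv:2501.05353.
\bibitem[GrJ]{GrJ} G.~Grimmett and S.~Janson, Random even graphs, \emph{Electron. J. Combin.} 16 (2009).
\bibitem[JP]{JP} M.~Jarnicki and P.~Pflug, \emph{Separately analytic functions}, European Mathematical Society, 2011.
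\bibitem[KST]{KST} L.~K\"ohler-Schindler and V.~Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} 172 (2023).
\bibitem[Leb]{Leb} J.~Lebowitz, GHS and other inequalities, \emph{Comm. Math. Phys.} 35 (1974).
\bibitem[Lis]{Lis} M.~Lis, The planar Ising model and total positivity, \emph{J. Stat. Phys.} 166 (2017).
\bibitem[LuW]{LuW} T.~Lupu and W.~Werner, A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field, \emph{Electron. Commun. Probab.} 21 (2016).
\bibitem[LW]{LW} M.~Langer and H.~Woracek, A local inverse spectral theorem for Hamiltonian systems, \emph{Inverse Problems} 27 (2011).
\bibitem[MW]{MW} B.~McCoy and T.~T.~Wu, \emph{The two-dimensional Ising model}, Harvard University Press, 1973.
\bibitem[New]{New} C.~Newman, Inequalities for Ising models and field theories which obey the Lee--Yang theorem, \emph{Comm. Math. Phys.} 41 (1975).
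\bibitem[OAI]{OAI} OpenAI, Conformal universality of bulk Ising correlations under weak interactions, preprint, 2026, github.com/openai/math.
\bibitem[PV]{PV} C.~Panagiotis and W.~Veitch, Subcritical sharpness for real-valued spin models, arXiv:2605.31344.
\bibitem[Qiu]{Qiu} Z.~Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.
\bibitem[Rem]{Rem} C.~Remling, \emph{Spectral theory of canonical systems}, De Gruyter, 2018.
\bibitem[Sch]{Sch} I.~J.~Schoenberg, On P\'olya frequency functions I, \emph{J. Analyse Math.} 1 (1951).
\bibitem[SG]{SG} B.~Simon and R.~Griffiths, The $(\vp^4)_2$ field theory as a classical Ising model, \emph{Comm. Math. Phys.} 33 (1973).
\bibitem[Sim]{Sim} B.~Simon, \emph{Phase transitions in the theory of lattice gases}, Cambridge University Press, 2026.
\end{thebibliography}

\end{document}
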